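\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\FX}{\F\langle X\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}

\title{Black-Box Factorization of Noncommutative Polynomials\\ over Finite Fields and the Rationals}
\author{Claude}
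\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arvind and Joglekar showed that a polynomial in the free algebra $\F\langle x_1,\ldots,x_n\rangle$ can be factored in randomized polynomial time if $\F$ is finite and the polynomial is given by an algebraic branching program. They asked about the rationals and about arithmetic circuits. We answer both questions.

\begin{itemize}
\item[] Over $\Q$ and over every finite field, a noncommutative polynomial of degree $d$, given by a circuit or only by a black box, can be factored into irreducibles in randomized time polynomial in $n$, $d$, the bit length of its coefficients and the size of the circuit. For branching programs and formulas over $\Q$ the algorithm is deterministic. The factors are returned in the same model as the input, along with a short description of all the other factorizations.

\item[] The algorithm does not linearize its input. It builds a space of matrices, of dimension $O(d^2\log d)$ regardless of the complexity of the input, whose common invariant subspaces correspond exactly to the right factors. These matrices are too rigid to encode the hard instances of the invariant subspace problem over $\Q$.
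\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a field $\F$ and noncommuting variables $X=\{x_1,\ldots,x_n\}$. The free algebra $\FX$ has the words over $X$ as a basis, and words multiply by concatenation. Degrees add under multiplication, so every nonconstant $f\in\FX$ has a \emph{complete factorization} $f=f_1f_2\cdots f_r$, in which each $f_i$ is nonconstant and is not a product of two nonconstant polynomials. We identify two complete factorizations if corresponding factors agree up to scalars. Even then there can be several, as $x(1+yx)=(1+xy)x$ shows.

Arvind and Joglekar \cite{AJ22} gave the first polynomial-time algorithm for inhomogeneous $f$. It is randomized, it needs $\F$ to be finite, and it needs $f$ to be given by an algebraic branching program (ABP). Both restrictions come from the method, which turns the ABP into a matrix of linear forms and then factors that matrix. Circuits can be exponentially smaller than ABPs \cite{Nis91}, and no small linear matrix is available for them. Over $\Q$, factoring linear matrices is at least as hard as factoring square-free integers \cite{AJ23}. The rational case and the circuit case are the two open problems stated in \cite{AJ22}.

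In this paper we remove both restrictions. The result is a counterpart, for the free algebra, of the theorems of Kaltofen \cite{Kal89} and Kaltofen and Trager \cite{KT90} on commutative polynomials.

\subsection{Overview of the results}

Let $d$ be a given bound on $\deg f$. Over $\Q$, let $b$ be a given bound on the bit length of the coefficients of $f$, written over a common denominator. \emph{Polynomial time} means time polynomial in $n$, in $d$, in $\log q$ (over $\F_q$) or $b$ (over $\Q$), and in the length of the circuit, ABP or formula, if there is one. For ABPs and formulas, $d$ and $b$ are automatically polynomial in the input length. For circuits some degree bound is needed, since $x^{2^s}$ has a circuit of size $O(s)$ and $2^s$ irreducible factors.

\begin{maintheorem}
Let $\F$ be $\Q$ or a finite field $\F_q$, and let $f\in\FX$ be nonconstant.
\begin{enumerate}
\item If $f$ is given by a black box or by an arithmetic circuit, a complete factorization $f=f_1\cdots f_r$ can be computed in randomized polynomial time.
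\item If $f$ is given by an ABP or a formula, a complete factorization can be computed in deterministic polynomial time over $\Q$. Over $\F_q$ the same holds apart from calls to univariate factorization.
\item The factors are output in the same model as $f$. The black box for a factor makes one query to $f$ per evaluation. A formula of size $s$ yields formulas of size $O(s^3)$.
\item Within the same bounds one can compute a partial order on $\{1,\ldots,r\}$ whose linear extensions are in bijection with the complete factorizations of $f$, and output the factorization that belongs to any given linear extension.
\end{enumerate}
\end{maintheorem}

The proof has three steps. Here we take $d=\deg f$.

\begin{itemize}
\item \textbf{A small space that sees every factor.} We choose a tuple $Y$ of $\ell\times\ell$ matrices, with $\ell$ about $d$, at which $f$ and its top homogeneous part are invertible. Letting $x_i$ act on sequences of vectors by a shift followed by $Y_i$ turns $f$ into a linear recurrence. Its solution space $V(f)$ has dimension $\ell d$, and each right factor $h$ gives a subspace $V(h)$. Left factors give subspaces $U(g)$ of a dual space $U(f)$ in the same way.

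\item \textbf{Recognizing the subspaces that come from factors.} To $u\in U(f)$ and $v\in V(f)$ we attach a matrix of polynomials with $f$ in its corner. It has rank one precisely when some factorization $f=gh$ has $u\in U(g)$ and $v\in V(h)$. The obstruction to rank one is a Schur complement, and it is \emph{bilinear} in $u$ and $v$. Its Taylor coefficients therefore define linear operators on $V(f)$, and their common invariant subspaces are exactly the $V(h)$ (Theorem~\ref{thm:structure}). Polynomially many Taylor orders suffice, so the operators can be found by identity testing.

\item \textbf{Reading off the factors.} A maximal chain of invariant subspaces corresponds to a complete factorization. Each factor is obtained from a single evaluation of $f$ at block triangular matrices built from $Y$, using two vectors supplied by the chain (Lemma~\ref{lem:extract}).
\end{itemize}

The first two steps make sense over every field. They do not distinguish between polynomials that vanish on all scalars and those that do not. One consequence is that noncommutative circuits of polynomial degree, ABPs and formulas are closed under taking factors over every field (Corollary~\ref{cor:closure}).

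\subsection{Randomness and small finite fields}

Randomness enters in two places only: polynomial identity testing (PIT) in the model of the input, and univariate factorization over $\F_q$. Small fields need no separate algorithm, since they only increase $\ell$ by a logarithmic factor. In fixed characteristic, univariate factorization is deterministic \cite{Ber70}. A recent preprint \cite{OAI26} announces a deterministic algorithm for all prime fields, which by the reduction in \cite{Ber70} would make part~2 deterministic over every $\F_q$. Nothing below depends on that preprint.

The use of PIT cannot be avoided. If $y,z$ are new variables, then $f+yz$ is reducible only when $f=0$. Indeed, comparing top degrees in $y,z$ shows that a nontrivial factorization is, up to scalars, $(y+g)(z+h)$ with $g,h\in\FX$, and then $yh+gz=0$ forces $g=h=0$. So over a fixed finite field, factoring circuits of polynomial degree and testing them for zero are equivalent under deterministic polynomial-time reductions. The commutative analogue is due to Kopparty, Saraf and Shpilka \cite{KSS15}.

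\subsection{Finite fields versus rationals}

Over finite fields we find invariant subspaces with R\'onyai's algorithm \cite{Ron90}, as \cite{AJ22} does. Over $\Q$ the general problem is hard \cite{AJ23}. The difficulty lies in telling a simple module from a direct sum of two copies of one simple module, as with a quaternion algebra acting on itself. Our modules never have a subquotient of the second kind, over any extension field. This is a form of Cohn's theorem that factor lattices in free algebras are distributive \cite[Chapter~4]{Coh06}. What remains is to split commutative algebras, which reduces to factoring in $\Q[t]$. There is no conflict with \cite{AJ23}, whose hard instances are matrices and not single polynomials.

\subsection{Related research}

\noindent\textit{Algorithmic:} The strongest earlier result we know of is that of \cite{AJ22}. Arvind, Joglekar and Rattan \cite{AJR18} handle circuits and black boxes for homogeneous polynomials, where factorization is unique. Arvind and Joglekar \cite{AJ23} reduce the general problem to two variables. The methods of Davenport and Caruso \cite{Car10} and of Schrempf \cite{Sch19} solve systems of polynomial equations and come with no polynomial bound. Lu \cite{Lu26} has recently given a deterministic reconstruction algorithm for black-box ABPs over $\Q$, which can be run before our part~2. It does not apply to circuits.

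\smallskip
\noindent\textit{Mathematical:} Factors are related to invariant subspaces in Cohn's theory \cite{Coh06}, in the work of Helton, Klep and Vol\v{c}i\v{c} \cite{HKV18,HKV20}, and, for nonzero constant term, by \'Anh and Mantese \cite{AM24}. The modules in those works are roughly as large as a smallest ABP for $f$. The new point here is a module whose dimension depends only on $\deg f$ and which can be computed from evaluations.

Several ingredients are borrowed. Solution spaces of recurrences and the Bezoutian pairing come from the theory of univariate matrix polynomials \cite{GLR82}. Evaluation at block triangular matrices and Taylor expansion about a matrix point belong to noncommutative calculus \cite{KVV14}, and such expansions are used for factorization in \cite{HKV20,AJ22}. Truncated series are used to compute noncommutative rank in \cite{CM23}. Replacing a large module by a small one with the same submodule lattice is the aim of condensation in computational representation theory \cite{LMR94}, although our construction is different.

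\smallskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:prelim} collects the results we cite and fixes the models. Section~\ref{sec:basic} proves the correspondence between factors and invariant subspaces. Section~\ref{sec:finite} gives the algorithm and completes it over finite fields. Section~\ref{sec:Q} treats the rationals and then the set of all factorizations. Two elementary estimates are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We write $[w]p$ for the coefficient of the word $w$ in a polynomial or power series $p$, and $p^{(j)}$ for its homogeneous part of degree $j$. The empty word is $\epsilon$. If $f=gh$, then $g$ is a \emph{left factor} and $h$ is a \emph{right factor} of $f$. If $f=gph$, then $p$ is a \emph{factor}. Constants are allowed in all three cases.

\subsection*{Matrices of rank one}

\begin{theorem}[Cohn, Amitsur]\label{thm:rankone}
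Let $M$ be a matrix over $\FX$. Suppose that $\rank M(T)\le N$ for every $N$ and every tuple $T$ of $N\times N$ matrices over $\overline{\F}$. Then $M$ is the product of a column and a row with entries in $\FX$.
\end{theorem}

This combines two standard facts. First, the least inner dimension of a factorization of $M$ over $\FX$ equals the rank of $M$ over the free skew field \cite[Section~7.5]{Coh06}. So if the conclusion fails, some $2\times2$ submatrix is invertible over that skew field. Second, such a submatrix takes an invertible value at some matrix tuple \cite{Ami66} (see also \cite{DM17}), and this value has rank $2N$.

\subsection*{Invariant subspaces}

A subspace is \emph{invariant} under a set of linear operators if each of them maps it into itself. We regard the ambient space as a module over the unital algebra that the operators generate.

\begin{theorem}[R\'onyai \cite{Ron90}]\label{thm:ronyai}
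Given square matrices over $\F_q$, one can find a nonzero proper common invariant subspace, or decide that there is none, in deterministic polynomial time with an oracle for factoring univariate polynomials over $\F_q$.
\end{theorem}

Univariate factorization takes randomized polynomial time over $\F_q$ \cite{Ber70} and deterministic polynomial time over $\Q$ \cite{LLL82}.

\subsection*{Circuits, branching programs and black boxes}

Circuits, formulas and ABPs are as in \cite{Nis91}, with affine linear forms allowed on the edges of an ABP. A \emph{black box} for $f$ returns $f(T)$ for any tuple $T$ of square matrices over $\F$ of a common size, and we pay for writing the query and reading the answer. Matrices over a finite extension of $\F$ can be queried through the regular representation.

Over $\Q$, input circuits have integer constants. Such a circuit provides a polynomial-time black box even if its intermediate values are huge. If $\delta$ is a common denominator for $T$, then $\delta^df(T)$ is an integer matrix with a known polynomial bound on its bit length. We can therefore compute it modulo a large enough integer coprime to $\delta$.

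\begin{definition}
A \emph{matrix projection} of $p\in\FX$, of dimension $D$, is a polynomial $\xi^Tp(M_1,\ldots,M_n)\eta$. Here $\xi,\eta\in\F^D$, and the $M_i$ are $D\times D$ matrices of affine linear forms, possibly in new variables.
\end{definition}

A black box, circuit or ABP for $p$ gives one for a matrix projection of $p$, with overhead polynomial in $D$ and the number of variables. For a black box we make one query with block matrices. For a circuit we replace each gate by a $D\times D$ array of gates, and for an ABP we replace each vertex by $D$ vertices. These three models are also preserved, with polynomial overhead, by sums and by iterated products of matrices. Formulas will be treated as ABPs until the output stage.

Two matrix projections are used repeatedly. The part $p^{(j)}$ is the top right entry of $p(x_1J,\ldots,x_nJ)$, where $J$ is the upper shift matrix of size $j+1$. For $w=x_{i_1}\cdots x_{i_k}$, the quotient $\partial_wp=\sum_m([wm]p)\,m$ is entry $(0,k)$ of $p$ at the matrices $M_i=x_iE_{k,k}+\sum_{j:\,i_j=i}E_{j-1,j}$. Its value at $0$ is $[w]p$.

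PIT takes randomized polynomial time for black boxes of polynomial degree \cite{BW05}, and deterministic polynomial time for ABPs \cite{RS05}.

\begin{lemma}\label{lem:words}
Let $\pi_1,\ldots,\pi_k$ be polynomials of polynomial degree, given in one of the three models. Over $\Q$, assume that their coefficients have polynomial bit length. In deterministic polynomial time with PIT calls in that model, we can
\begin{enumerate}
\item find a word with nonzero coefficient in $\pi_1$, if $\pi_1\neq0$;
\item find a basis for the span of the vectors $([w]\pi_1,\ldots,[w]\pi_k)$, where $w$ ranges over all words.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, start from $w=\epsilon$ and keep $\partial_w\pi_1\ne0$. If $[w]\pi_1=0$, then $\partial_{wx}\pi_1\neq0$ for some variable $x$. Find it by PIT and append it to $w$.

For the second part, maintain a set of words, initially empty. Compute a basis for the vectors $\kappa\in\F^k$ such that $\sum_i\kappa_i\pi_i$ has coefficient zero on each of these words. If $\sum_i\kappa_i\pi_i\ne0$ for some basis vector, add a word on which it is nonzero and repeat. The dimension drops each time, so there are at most $k$ additions. At the end, the chosen coefficient vectors have the same annihilator as the set of all coefficient vectors, and hence the same span. Each basis is computed afresh from coefficients of the $\pi_i$, so bit lengths do not accumulate.
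\end{proof}

\section{Some Basic Results}\label{sec:basic}

In this section $\F$ is any field and $f\in\FX$ has degree exactly $d\ge1$.

\subsection*{Base points and solution spaces}

\begin{definition}
A \emph{base point} for $f$, of dimension $\ell$, is a tuple $Y=(Y_1,\ldots,Y_n)$ of $\ell\times\ell$ matrices over $\F$ such that $f(Y)$ and $f^{(d)}(Y)$ are both invertible.
\end{definition}

Top homogeneous parts multiply, so a base point for $f$ is also one for every factor of $f$.

\begin{lemma}\label{lem:base}
There is a base point of dimension $\ell=O(d\log 2d)$, with $\ell=d$ if $|\F|\ge d^3+2$. Over $\Q$ or $\F_q$ it can be computed in deterministic polynomial time from a black box for $f$ and a word $w$ of length $d$ with $[w]f\neq0$.
\end{lemma}

\begin{proof}
Suppose first that $|\F|\ge d^3+2$. Index rows and columns by $\mathbb{Z}/d$, and consider tuples supported on the positions $(j,j+1)$. At any such tuple, $f^{(d)}$ is a diagonal matrix. Write $w=x_{i_1}\cdots x_{i_d}$, and for $k\in\mathbb{Z}/d$ put
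\[
Y^{[k]}_i=\sum_{j:\,i_j=i}E_{k+j-1,\,k+j}.
\]
Entry $(k,k)$ of $f^{(d)}(Y^{[k]})$ is $[w]f\ne0$. Interpolate a curve $Y(t)$ of degree less than $d$ through these $d$ tuples. Every diagonal entry of $f^{(d)}(Y(t))$ is then a nonzero polynomial in $t$, so the determinant is nonzero and has degree less than $d^3$. Trying $d^3$ values of $t$, we find $Y'$ with $f^{(d)}(Y')$ invertible. Now $\det f(tY')$ has degree exactly $d^2$. Trying $d^2+1$ nonzero values $\tau$, we find a base point $\tau Y'$.

If $|\F|<d^3+2$, do this over the smallest extension with at least $d^3+2$ elements. It has degree $O(\log2d)$ and can be constructed by exhaustive search. Then replace each entry by its matrix in the regular representation, which preserves invertibility.
\end{proof}

Fix a base point $Y$. Let $v=(v_1,v_2,\ldots)$ denote an infinite sequence of column vectors in $\F^\ell$, and $u=(u_1,u_2,\ldots)$ an infinite sequence of row vectors. The algebra $\FX$ acts on the former from the left and on the latter from the right:
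\[
(p\cdot v)_k=\sum_jp^{(j)}(Y)\,v_{k+j},\qquad (u\cdot p)_k=\sum_ju_{k+j}\,p^{(j)}(Y).
\]
For a factor $p$ of $f$, put
\[
V(p)=\{v: p\cdot v=0\},\qquad U(p)=\{u: u\cdot p=0\}.
\]
These are solution spaces of recurrences with invertible leading coefficient. The first $\deg p$ terms of a solution are arbitrary and determine the rest, so both spaces have dimension $\ell\deg p$. We use the first $d$ terms as coordinates on $U(f)$ and $V(f)$. If $f=gh$, then $U(g)\subseteq U(f)$ and $V(h)\subseteq V(f)$.

For any polynomial $p$, define the bilinear form
\[
\pair{u}{v}_p=\sum_{i,j\ge1}u_i\,p^{(i+j-1)}(Y)\,v_j .
\]
We abbreviate $\pair{u}{v}_f$ to $\pair{u}{v}$.

\begin{lemma}\label{lem:dual}
The pairing $\pair{\cdot}{\cdot}$ between $U(f)$ and $V(f)$ is nondegenerate. If $f=gh$, then $U(g)=V(h)^\perp$.
\end{lemma}

\begin{proof}
The Gram matrix has $d\times d$ blocks, with $f^{(d)}(Y)$ on the antidiagonal and zeros below it. So it is invertible. Next,
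\[
\pair{u}{v}_{gh}=\pair{u}{h\cdot v}_g+\pair{u\cdot g}{v}_h .
\]
By linearity it suffices to check this for words $g,h$, where it amounts to splitting the sum into the terms with $i\le|g|$ and those with $i>|g|$. Hence $U(g)$ and $V(h)$ are orthogonal. Their dimensions add up to $\ell d$.
\end{proof}

\subsection*{Cutting off prefixes and suffixes}

For a nonempty word $w$, define the column $\hat u(w)=(u_{|w|}\,w(Y))^T$ and the row $\hat v(w)=(w(Y)\,v_{|w|})^T$. For any word $w$ put
\[
A_u(w)=\sum_{w=w'm}\hat u(w')\,m,\qquad
B_v(w)=\sum_{w=mw''}m\,\hat v(w''),\qquad
C_{u,v}(w)=\sum_{w=w'mw''}\hat u(w')\,m\,\hat v(w''),
\]
where $w'$ and $w''$ must be nonempty and $m$ may be empty. Extend these maps linearly to $\FX$. Thus $A_u(p)$ is a column of $\ell$ polynomials, $B_v(p)$ is a row of $\ell$ polynomials, and $C_{u,v}(p)$ is an $\ell\times\ell$ matrix of polynomials. They are linear in $u$ and in $v$, and their entries have degree less than $\deg p$.

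\begin{lemma}[Product rules]\label{lem:product}
For all $g,h\in\FX$ and all sequences $u,v$,
\begin{align*}
A_u(gh)&=A_u(g)\,h+A_{u\cdot g}(h),\\
B_v(gh)&=g\,B_v(h)+B_{h\cdot v}(g),\\
C_{u,v}(gh)&=A_u(g)\,B_v(h)+C_{u\cdot g,\,v}(h)+C_{u,\,h\cdot v}(g).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $g$ and $h$ are words. For nonempty $w$, the definitions give $\hat u(gw)=\widehat{u\cdot g}(w)$ and $\hat v(wh)=\widehat{h\cdot v}(w)$. Split the sum for $C_{u,v}(gh)$ into three disjoint cases: $|w'|\le|g|$ and $|w''|\le|h|$; or $|w'|>|g|$; or $|w''|>|h|$. These give the three terms in order. The first two rules follow in the same way, with two cases each.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $p$ be a factor of $f$ of degree $e$. Let $v\in V(p)$ be nonzero, with first nonzero term $v_k$, so that $k\le e$. Then $B_v(p)$ is nonzero and has degree $e-k$. The same holds for $A_u(p)$ with $u\in U(p)$.
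\end{lemma}

\begin{proof}
Suffixes shorter than $k$ contribute nothing, so the degree is at most $e-k$. The coefficient of a word $m$ of length $e-k$ is the transpose of
\[
\sum_{|w''|=k}([mw'']p)\,w''(Y)\,v_k .
\]
Suppose all these vectors vanish. Multiply each on the left by $m(Y)$ and sum over $m$. This gives $p^{(e)}(Y)v_k=0$, which is impossible. The proof for $A_u$ is symmetric.
\end{proof}

For $e\ge1$, call an element of $V(p)$ or $U(p)$ an \emph{impulse for $p$} if its first nonzero term is the $e$-th. Impulses exist because the first $e$ terms are arbitrary. By Lemma~\ref{lem:degree}, an impulse makes $B_v(p)$, respectively $A_u(p)$, a nonzero \emph{scalar} vector.

\subsection*{Factors as invariant subspaces}

Introduce $n\ell^2$ noncommuting variables $Z=\{z_{i\alpha\beta}\}$. Let $\sigma$ be the homomorphism from $\FX$ to the $\ell\times\ell$ matrices over $\F\langle Z\rangle$ given by
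\[
\sigma(x_i)=Y_i+(z_{i\alpha\beta})_{\alpha,\beta}.
\]
We apply $\sigma$ to matrices entry by entry, obtaining block matrices. For a factor $p$ of $f$, the constant term of $\sigma(p)$ is $p(Y)$. So $\sigma(p)$ is invertible over the power series ring $\F\langle\!\langle Z\rangle\!\rangle$.

\begin{definition}
The \emph{defect} of $u\in U(f)$ and $v\in V(f)$ is the $\ell^2\times\ell^2$ matrix of power series
\[
\Phi(u,v)=\sigma(C_{u,v}(f))-\sigma(A_u(f))\,\sigma(f)^{-1}\,\sigma(B_v(f)).
\]
\end{definition}

The defect is bilinear in $u$ and $v$. The next lemma is the central one.

\begin{lemma}\label{lem:key}
Let $U\subseteq U(f)$ and $V\subseteq V(f)$ be subspaces. Then $\Phi$ vanishes on $U\times V$ if and only if there is a factorization $f=gh$, possibly trivial, with $U\subseteq U(g)$ and $V\subseteq V(h)$.
\end{lemma}

\begin{proof}
Suppose $f=gh$, $u\cdot g=0$ and $h\cdot v=0$. Lemma~\ref{lem:product} gives
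\[
A_u(f)=A_u(g)\,h,\qquad B_v(f)=g\,B_v(h),\qquad C_{u,v}(f)=A_u(g)\,B_v(h).
\]
Since $\sigma(h)\sigma(f)^{-1}\sigma(g)=I$, we get $\Phi(u,v)=0$.

Conversely, suppose that $\Phi$ vanishes on $U\times V$. Choose bases of $U$ and $V$, and form the matrix
\[
M=\begin{pmatrix}f&B\\A&C\end{pmatrix}
\]
over $\FX$. Here $A$, $B$ and $C$ are assembled from the blocks $A_u(f)$, $B_v(f)$ and $C_{u,v}(f)$, as $u$ and $v$ run through the bases. By assumption,
\begin{equation}\label{eq:throughl}
\sigma(M)=\begin{pmatrix}\sigma(f)\\ \sigma(A)\end{pmatrix}\begin{pmatrix}I_\ell&\sigma(f)^{-1}\sigma(B)\end{pmatrix}.
\end{equation}

We check the hypothesis of Theorem~\ref{thm:rankone}. Let $T$ be a tuple of $\ell N\times\ell N$ matrices over $\overline\F$. Substitute for $z_{i\alpha\beta}$ the $(\alpha,\beta)$ block of $t\,(T_i-Y_i\otimes I_N)$, where $t$ is a commuting indeterminate. This maps power series in $Z$ to $N\times N$ matrices over $\overline\F[[t]]$. By \eqref{eq:throughl}, the matrix $M(Y\otimes I_N+t(T-Y\otimes I_N))$ has rank at most $\ell N$. Its minors of order $\ell N+1$ are thus zero polynomials in $t$, and setting $t=1$ gives $\rank M(T)\le\ell N$. Applying this to the direct sum of $\ell$ copies of a tuple $T'$ of size $N$ gives $\rank M(T')\le N$.

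So $M$ is a column times a row. Let $g$ be the first entry of the column and $h$ the first entry of the row. Then $f=gh$, every entry of $B$ lies in $g\FX$, and every entry of $A$ lies in $\FX h$.

Take $v\in V$ and put $v'=h\cdot v$. Then $v'\in V(g)$, since $f\cdot v=0$. By Lemma~\ref{lem:product},
\[
B_{v'}(g)=B_v(f)-g\,B_v(h).
\]
The entries on the right lie in $g\FX$, and those on the left have degree less than $\deg g$. Hence $B_{v'}(g)=0$, and Lemma~\ref{lem:degree} gives $v'=0$. Thus $V\subseteq V(h)$. Symmetrically, $U\subseteq U(g)$.
\end{proof}

Fix a position $\iota$ in the matrix $\Phi$ and a word $\omega$ over $Z$. By Lemma~\ref{lem:dual}, there is a unique linear operator $S_{\iota,\omega}$ on $V(f)$ such that
\begin{equation}\label{eq:operators}
\pair{u}{S_{\iota,\omega}v}=[\omega]\,\Phi(u,v)_\iota\qquad\text{for all }u\in U(f),\ v\in V(f).
\end{equation}
Let $\cS$ be the span of all these operators. From now on, \emph{invariant} means invariant under $\cS$.

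\begin{theorem}\label{thm:structure}
The invariant subspaces of $V(f)$ are exactly the spaces $V(h)$, where $h$ is a right factor of $f$. For right factors $h$ and $h'$, we have $V(h)\subseteq V(h')$ if and only if $h$ is a right factor of $h'$. Consequently, the complete factorizations of $f$ are in bijection with the maximal chains of invariant subspaces.
\end{theorem}

\begin{proof}
A subspace $W$ is invariant if and only if $\pair{W^\perp}{\cS W}=0$, that is, if and only if $\Phi$ vanishes on $W^\perp\times W$. By Lemmas~\ref{lem:key} and~\ref{lem:dual}, this happens exactly when some right factor $h$ satisfies $W\subseteq V(h)$ and $W^\perp\subseteq V(h)^\perp$. These two inclusions say that $W=V(h)$.

If $h'=ph$, then clearly $V(h)\subseteq V(h')$. Conversely, let $f=gh=g'h'$ and $V(h)\subseteq V(h')$. We may assume that $h$ is nonconstant. Take an impulse $v\in V(h)$. Lemma~\ref{lem:product} gives
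\[
g\,B_v(h)=B_v(f)=g'\,B_v(h').
\]
Since $B_v(h)$ is a nonzero scalar row, $g=g'p$ for some $p$. Cancelling $g'$ from $g'ph=g'h'$ gives $h'=ph$.

In particular $V(h)$ determines $h$ up to a scalar. A chain $0=V(h_0)\subsetneq\cdots\subsetneq V(h_r)=V(f)$, with $h_0=1$ and $h_r=f$, therefore amounts to a factorization $f=p_r\cdots p_1$, where $h_j=p_jh_{j-1}$ and $p_j$ is nonconstant. The chain can be refined at step $j$ exactly when $p_j$ is reducible.
\end{proof}

\begin{remark}\label{rem:extension}
If $\K$ is an extension field of $\F$, then $Y$ is still a base point over $\K$, and the construction over $\K$ yields $V(f)\otimes\K$ and $\cS\otimes\K$. So the same operators describe the factorizations of $f$ over every extension. For example, by Burnside's theorem $f$ is absolutely irreducible if and only if $\cS$ and the identity generate the full matrix algebra.
\end{remark}

\section{Polynomial factorization: finite fields}\label{sec:finite}

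Theorem~\ref{thm:structure} leaves three tasks: to compute $\cS$, to find a maximal chain of invariant subspaces, and to turn the chain into factors. The first and third are done here for both $\F_q$ and $\Q$. We keep the notation of Section~\ref{sec:basic}.

\subsection{Computing the operators}

\begin{lemma}\label{lem:projection}
For $u\in U(f)$ and $v\in V(f)$, every entry of $A_u(f)$, $B_v(f)$ and $C_{u,v}(f)$ is an explicit matrix projection of $f$ of dimension $2\ell d+1$.
\end{lemma}

\begin{proof}
Identify $u$ with the row $(u_1,\ldots,u_d)$ and $v$ with the column $(v_1;\ldots;v_d)$, both of length $\ell d$. Fix $\alpha,\beta\in\{1,\ldots,\ell\}$. Define scalar matrices $G_i,H_i$, columns $\mu_i$ and rows $\lambda_i$ by requiring, for all $u$ and $v$,
\begin{align*}
uG_i&=(u_2Y_i,\ldots,u_dY_i,0),& u\mu_i&=(u_1Y_i)_\alpha,\\
H_iv&=(Y_iv_2;\ldots;Y_iv_d;0),& \lambda_iv&=(Y_iv_1)_\beta .
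\end{align*}
Put
\begin{equation}\label{eq:block}
M_i=\begin{pmatrix}G_i&\mu_i&0\\0&x_i&\lambda_i\\0&0&H_i\end{pmatrix},
\qquad\text{and write}\qquad
p(M)=\begin{pmatrix}p(G)&\mathsf a(p)&\mathsf c(p)\\0&p&\mathsf b(p)\\0&0&p(H)\end{pmatrix}.
\end{equation}
For a word $w$, expanding the product gives
\[
\mathsf c(w)=\sum_{w=w_1x_imx_jw_2}w_1(G)\,\mu_i\,m\,\lambda_j\,w_2(H).
\]
If $|w|\le d$, then $u\,w_1(G)\mu_i=\hat u(w_1x_i)_\alpha$ and $\lambda_jw_2(H)\,v=\hat v(x_jw_2)_\beta$. Hence $u\,\mathsf c(f)\,v=C_{u,v}(f)_{\alpha\beta}$. In the same way, $u\,\mathsf a(f)=A_u(f)_\alpha$ and $\mathsf b(f)\,v=B_v(f)_\beta$.
\end{proof}

The next lemma limits how much of the series $\Phi$ we must inspect. Its bound depends only on degrees, and not on the size of any representation.

\begin{lemma}\label{lem:order}
Let $\left(\begin{smallmatrix}P&\mathbf b\\ \mathbf a&c\end{smallmatrix}\right)$ be a $(k+1)\times(k+1)$ matrix over $\F\langle Z\rangle$ with entries of degree at most $d$, where $P$ is $k\times k$ and has invertible constant term. If the series $\rho=c-\mathbf aP^{-1}\mathbf b$ is nonzero, then some word of length at most $(k+1)d$ has a nonzero coefficient in it.
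\end{lemma}

\begin{proof}
Let $\nu$ be least with $\rho^{(\nu)}\ne0$, and assume $\nu\ge1$. By Lemma~\ref{lem:base}, there is a tuple $T$ of matrices, of some size $N$, with $\rho^{(\nu)}(T)$ invertible. Over $\F[[t]]$, the Schur complement formula gives
\[
\det\begin{pmatrix}P(tT)&\mathbf b(tT)\\ \mathbf a(tT)&c(tT)\end{pmatrix}=\det P(tT)\cdot\det\rho(tT).
\]
The right side is nonzero and vanishes to order exactly $\nu N$ at $t=0$. The left side is a polynomial of degree at most $(k+1)Nd$. So $\nu\le(k+1)d$.
\end{proof}

\begin{theorem}\label{thm:operators}
Let $f$ be given by a black box, circuit or ABP over $\Q$ or $\F_q$. A base point and a basis of $\cS$ can be computed in deterministic polynomial time with PIT calls in the same model.
\end{theorem}

\begin{proof}
Test the homogeneous parts of $f$ to find its exact degree $d$. Find a word of $f^{(d)}$ by Lemma~\ref{lem:words}, and a base point by Lemma~\ref{lem:base}. Let $u^1,\ldots,u^{\ell d}$ and $v^1,\ldots,v^{\ell d}$ be the coordinate bases of $U(f)$ and $V(f)$.

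Fix one of the $\ell^4$ positions $\iota$, and consider the $(\ell d)^2$ series $\Phi(u^i,v^j)_\iota$. By bilinearity, any linear combination of them equals $\sum_i\Phi(u^i,\tilde v^i)_\iota$ for suitable $\tilde v^i\in V(f)$. This has the form $c-\mathbf aP^{-1}\mathbf b$, where $P$ is the direct sum of $\ell d$ copies of $\sigma(f)$ and all entries have degree at most $d$. By Lemma~\ref{lem:order}, the combination is zero as soon as it is zero up to degree
\[
\Delta=(\ell^2d+1)d .
\]
So the series and their truncations to degree $\Delta$ satisfy the same linear relations. Equivalently, their coefficient vectors have the same span.

The matrix $\Psi=I-f(Y)^{-1}\sigma(f)$ has zero constant term. Up to degree $\Delta$ we may therefore replace $\sigma(f)^{-1}$ by
\[
\sum_{j=0}^{\Delta}\Psi^j\,f(Y)^{-1}.
\]
By Lemma~\ref{lem:projection}, the entries of $\sigma(f)$, $\sigma(A_u(f))$, $\sigma(B_v(f))$ and $\sigma(C_{u,v}(f))$ are matrix projections of $f$ of polynomial dimension. The truncations are obtained from these by iterated matrix products, sums, and one extraction of homogeneous parts. They are thus available in the model of $f$ with polynomial overhead. Over $\Q$ their coefficients have polynomial bit length. Each is a sum of at most exponentially many products, and each product involves polynomially many coefficients of $f$ and entries of $Y$ and $f(Y)^{-1}$.

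Lemma~\ref{lem:words} now gives a basis for the span of the $\ell d\times\ell d$ matrices $([\omega]\Phi(u^i,v^j)_\iota)_{i,j}$. By \eqref{eq:operators}, multiplying them on the left by the inverse Gram matrix of the pairing gives operators that span all $S_{\iota,\omega}$ for this $\iota$. Do this for every $\iota$ and select a basis.
\end{proof}

\subsection{Recovering the factors}

\begin{lemma}[Factor extraction]\label{lem:extract}
Let $f=gph$ over any field. If $g$ is nonconstant, let $u\in U(g)$ be an impulse for $g$. If $h$ is nonconstant, let $v\in V(h)$ be an impulse for $h$. Put
\[
\Pi=\begin{cases}
C_{u,v}(f)&\text{if $g$ and $h$ are both nonconstant},\\
A_u(f)&\text{if only $g$ is nonconstant},\\
B_v(f)&\text{if only $h$ is nonconstant},\\
f&\text{otherwise}.
\end{cases}
\]
Then $\Pi=p\,\Gamma$ for a nonzero scalar matrix $\Gamma$.
\end{lemma}

\begin{proof}
In the first case $u\cdot g=0$ and $h\cdot v=0$, and hence also $ph\cdot v=0$. Applying Lemma~\ref{lem:product} twice gives
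\[
C_{u,v}(f)=A_u(g)\,B_v(ph)=A_u(g)\,p\,B_v(h).
\]
By Lemma~\ref{lem:degree}, $A_u(g)$ is a nonzero scalar column and $B_v(h)$ is a nonzero scalar row. In the second case $A_u(f)=A_u(g)\,ph$, and in the third $B_v(f)=gp\,B_v(h)$. The fourth case is immediate.
\end{proof}

\begin{corollary}\label{cor:closure}
Over any field, every factor of a polynomial $f$ of degree $d\ge1$ is a matrix projection of $f$ of dimension $O(d^2\log2d)$. If $f$ has a circuit or an ABP of size $s$, each factor has one of size polynomial in $s$, $d$ and $n$. If $f$ has a formula of size $s$, each factor has one of size $O(s^3)$.
\end{corollary}

\begin{proof}
Combine Lemmas~\ref{lem:base}, \ref{lem:projection} and~\ref{lem:extract}. The bound for formulas is Lemma~\ref{lem:formula} in the appendix.
\end{proof}

We can now state the algorithm.

\medskip
\noindent\textbf{Procedure Factor$(f)$}
\begin{enumerate}
\item Compute a base point $Y$ and a basis of $\cS$, by Theorem~\ref{thm:operators}.
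\item Compute a maximal chain $0=W_0\subsetneq W_1\subsetneq\cdots\subsetneq W_r=V(f)$ of invariant subspaces. Put $e_j=(\dim W_j)/\ell$.
\item For $j=1,\ldots,r$:
\begin{enumerate}
\item If $j>1$, find a nonzero $v\in W_{j-1}$ whose first $e_{j-1}-1$ terms vanish. If $j<r$, find a nonzero $u\in W_j^\perp$ whose first $d-e_j-1$ terms vanish.
\item Form the matrix $\Pi$ of Lemma~\ref{lem:extract}. Let $\tilde p_j$ be an entry of $\Pi$ whose value at $Y$ is nonzero.
\end{enumerate}
\item Rescale $\tilde p_1$ so that $\tilde p_r(Y)\cdots\tilde p_1(Y)=f(Y)$. Output $\tilde p_r,\ldots,\tilde p_1$ as matrix projections of $f$.
\end{enumerate}

\begin{lemma}\label{lem:correct}
Over $\Q$ or $\F_q$, the procedure outputs the complete factorization that corresponds to the chain of Step~2. Given that chain, Steps~3 and~4 take deterministic polynomial time. They return the factors in the model of $f$, as in part~3 of the Main Theorem.
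\end{lemma}

\begin{proof}
By Theorem~\ref{thm:structure}, the chain comes from a complete factorization $f=p_r\cdots p_1$. Fix $j$, and put $g=p_r\cdots p_{j+1}$ and $h=p_{j-1}\cdots p_1$. Then $W_{j-1}=V(h)$ and $\deg h=e_{j-1}$. By Lemma~\ref{lem:dual}, $W_j^\perp=U(g)$, and $\deg g=d-e_j$. So Step~3(a) finds impulses for $h$ and $g$, by solving linear systems.

By Lemma~\ref{lem:extract}, all entries of $\Pi$ are scalar multiples of $p_j$, and some entry is nonzero. As $p_j(Y)$ is invertible, evaluation at $Y$ detects the nonzero entries. The product $\tilde p_r\cdots\tilde p_1$ is then a nonzero multiple of $f$, and Step~4 fixes the scalar. Lemma~\ref{lem:projection} converts each factor into a one-query black box, a circuit or an ABP. For formulas we use Lemma~\ref{lem:formula}.
\end{proof}

\begin{theorem}\label{thm:finite}
Parts 1--3 of the Main Theorem hold over $\F_q$.
\end{theorem}

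\begin{proof}
For Step~2, start from the chain $0\subsetneq V(f)$ and apply Theorem~\ref{thm:ronyai} to its successive quotients until none can be refined. The chain never has length more than $d$. The other steps are covered by Theorem~\ref{thm:operators} and Lemma~\ref{lem:correct}. For black boxes and circuits, answer the PIT calls by \cite{BW05}, repeating each test often enough for a union bound. For ABPs and formulas, answer them by \cite{RS05}.
\end{proof}

\section{Factorization over the rationals}\label{sec:Q}

Only Step~2 of the procedure remains to be implemented over $\Q$.

\subsection{Finding invariant subspaces}

The following lemma holds over every field. Its proof is Cohn's argument for the distributivity of factor lattices \cite[Chapter~4]{Coh06}, carried over to $V(f)$ by Theorem~\ref{thm:structure}.

\begin{lemma}\label{lem:nosquare}
The module $V(f)$ has no subquotient of the form $L\oplus L$ with $L\ne0$.
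\end{lemma}

\begin{proof}
Let $t$ be a commuting indeterminate. We first show that every right factor of $f$ over $\F(t)$ is a scalar multiple of one over $\F$. Let $f=gh$ over $\F(t)$. Rescale $g$ and $h$ so that each has coefficients in $\F[t]$ with greatest common divisor $1$. Their product has the same property, because reducing modulo an irreducible polynomial of $\F[t]$ gives a free algebra over a field, which is a domain. So now $gh=cf$ with $c\in\F\setminus\{0\}$. Degrees in $t$ add in $\FX[t]$, and hence neither $g$ nor $h$ involves $t$.

By Theorem~\ref{thm:structure} and Remark~\ref{rem:extension}, every invariant subspace of $V(f)\otimes\F(t)$ therefore has a basis in $V(f)$. Now suppose that $W'/W\cong L\oplus L$ for invariant subspaces $W\subset W'$. The graph $\{(y,ty):y\in L\otimes\F(t)\}$ is a nonzero submodule of $(W'/W)\otimes\F(t)$. Its preimage has a basis in $V(f)$, so the graph is spanned by vectors of $L\oplus L$. But it contains no nonzero vector of $L\oplus L$.
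\end{proof}

\begin{lemma}\label{lem:minimal}
Let $\F=\Q$. Given a basis of $\cS$ and a proper invariant subspace $W$, we can compute in deterministic polynomial time an invariant subspace that is minimal among those strictly containing $W$.
\end{lemma}

\begin{proof}
We need a simple submodule of $V(f)/W$. The method is the usual one for matrix algebras \cite{FR85}, and Lemma~\ref{lem:nosquare} removes its hard case.

Let $\cA$ be the unital algebra that $\cS$ generates on $V(f)/W$. Compute a basis of $\cA$ consisting of products of at most $(\ell d)^2$ generators. In characteristic zero, Dickson's criterion says that the radical of $\cA$ is
\[
\{a\in\cA:\Tr(aa')=0\text{ for all }a'\in\cA\}.
\]
The vectors killed by the radical form the socle $\Sigma$, which is the sum of all simple submodules. We obtain the radical, then $\Sigma$, and then $E=\End_{\cA}(\Sigma)$ by solving three linear systems.

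The module $\Sigma\otimes\overline\Q$ is semisimple, because the characteristic is zero. By Lemma~\ref{lem:nosquare} over $\overline\Q$, its simple summands are pairwise nonisomorphic. Schur's lemma gives $E\otimes\overline\Q\cong\overline\Q^{\,k}$, where $k=\dim E$. In particular $E$ is commutative. It follows that $\Sigma=\bigoplus_iL_i$ with pairwise nonisomorphic simple modules $L_i$, and that $E=\prod_i\End_\cA(L_i)$ is a product of fields.

Let $\theta_1,\ldots,\theta_k$ be a basis of $E$, and consider $\theta=\sum_ij^{i-1}\theta_i$ for integers $j$. Any two of the $k$ homomorphisms $E\to\overline\Q$ agree on $\theta$ for fewer than $k$ values of $j$. So for some $j\in\{1,\ldots,k^3\}$ the minimal polynomial of $\theta$ has degree $k$, and then $E=\Q[\theta]$. Find such a $j$ and factor the minimal polynomial by \cite{LLL82}. Its irreducible factors correspond to the fields $\End_\cA(L_i)$. For any one of these factors $\pi$, the kernel of $\pi(\theta)$ on $\Sigma$ is one of the $L_i$.

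This is a fixed number of stages, each with polynomial bit complexity.
\end{proof}

We will apply Lemma~\ref{lem:minimal} up to $d$ times in succession, so we must prevent bit lengths from compounding.

\begin{lemma}\label{lem:bits}
Over $\Q$, the reduced echelon basis of every invariant subspace of $V(f)$ has bit length bounded by one fixed polynomial in $n$, $d$ and $b$.
\end{lemma}

\begin{proof}
The subspace is $V(h)$ for some factorization $f=gh$. Clear the denominator of $f$. By Gauss's lemma, proved as in Lemma~\ref{lem:nosquare}, we may take $g$ and $h$ to have integer coefficients. By Lemma~\ref{lem:height} in the appendix, the coefficients of $h$ then have $b+O(d^3\log2d)$ bits.

For $v\in V(f)$, the sequence $h\cdot v$ lies in $V(g)$, so it is zero as soon as its first $\deg g$ terms are. In the coordinates $v_1,\ldots,v_d$, the space $V(h)$ is therefore defined by
\[
\sum_jh^{(j)}(Y)\,v_{k+j}=0\qquad(1\le k\le d-\deg h).
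\]
This system has polynomial bit length. By Cramer's rule, so does the reduced echelon basis of its solution space.
\end{proof}

\begin{theorem}\label{thm:Q}
Parts 1--3 of the Main Theorem hold over $\Q$.
\end{theorem}

\begin{proof}
In Step~2, start from $W_0=0$. Obtain $W_{j+1}$ from $W_j$ by Lemma~\ref{lem:minimal}, and put its basis in reduced echelon form. By Lemma~\ref{lem:bits}, the inputs to all of the at most $d$ calls obey the same polynomial bound. So Step~2 takes deterministic polynomial time. Theorem~\ref{thm:operators} and Lemma~\ref{lem:correct} cover the other steps. The only remaining subroutine is PIT, which is randomized for black boxes and circuits and deterministic for ABPs and formulas.
\end{proof}

\subsection{Finding all factorizations}

The argument here applies to both $\Q$ and $\F_q$.

\begin{theorem}\label{thm:all}
Part 4 of the Main Theorem holds.
\end{theorem}

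\begin{proof}
A module with no subquotient $L\oplus L$, for $L$ simple, has a distributive lattice of submodules \cite{Cam75}. By Lemma~\ref{lem:nosquare} this applies to $V(f)$, whose length is $r$. By Birkhoff's representation theorem, the lattice of invariant subspaces is then the lattice of down-sets of a partial order $\preceq$ on $r$ elements. Maximal chains correspond to linear extensions of $\preceq$, and by Theorem~\ref{thm:structure} they also correspond to complete factorizations.

Label the elements so that the subspace $W_j$ from Step~2 corresponds to $\{1,\ldots,j\}$. Then $j\preceq i$ implies $j\le i$. For each $i$ we compute the subspace $J_i$ that corresponds to the down-set $D_i=\{k:k\preceq i\}$.

Start with $J=W_i$ and process $j=i-1,\ldots,1$ in turn. We maintain that, just before $j$ is processed, $J$ corresponds to $\{1,\ldots,j\}\cup D_i$. The submodule $W_j/W_{j-1}$ has an invariant complement in $J/W_{j-1}$ exactly when deleting $j$ from this set leaves a down-set. Any element of the set that lies strictly above $j$ belongs to $D_i$, so this happens exactly when $j\not\preceq i$.

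An invariant complement is the kernel of a linear retraction $J/W_{j-1}\to W_j/W_{j-1}$ that commutes with $\cS$. We can thus test for one, and find it, by solving a linear system. If there is one, replace $J$ by its preimage. If there is none, record that $j\preceq i$. At the end $J=J_i$. Over $\Q$ we keep $J$ in reduced echelon form and appeal to Lemma~\ref{lem:bits}.

This determines $\preceq$. A linear extension $i_1,\ldots,i_r$ gives the maximal chain whose $j$-th member is $J_{i_1}+\cdots+J_{i_j}$. Steps~3 and~4 turn that chain into the corresponding factorization.
\end{proof}

Theorems~\ref{thm:finite}, \ref{thm:Q} and~\ref{thm:all} together prove the Main Theorem.

\section{Concluding Remarks}

We have reduced factorization in the free algebra, over $\Q$ and over finite fields, to identity testing and univariate factorization. The reduction is deterministic and needs only evaluations of the input. We have not tried to optimize its running time, which is a polynomial of high degree. The largest cost is the expansion of the defect to order $\Delta$, which is about $d^4$. It would be useful to know whether a constant order suffices at a random base point.

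Our bounds are polynomial in the degree of $f$. They say nothing about low-degree factors of circuits of exponential degree, and we do not know whether such factors always have small circuits.

\appendix
\section{Appendix}

\subsection{Formulas for the factors}

The size of a formula, with gates of fan-in two, is measured here by its number of leaves.

\begin{lemma}\label{lem:formula}
Let $p$ have a formula of size $s$, and use the notation of \eqref{eq:block}. For every scalar row $u$ and scalar column $v$, the polynomials $u\,\mathsf a(p)$ and $\mathsf b(p)\,v$ have formulas of size at most $s^2$, and $u\,\mathsf c(p)\,v$ has a formula of size at most $s^3$. Over $\Q$ or $\F_q$ these formulas can be constructed in polynomial time.
\end{lemma}

\begin{proof}
We use induction on $s$, for all $u$ and $v$ at once. At a leaf the three polynomials are scalars. At a sum gate, the formulas for the two children are added. At a product gate $p=p_1p_2$, with children of sizes $s_1$ and $s_2$, put $u'=u\,p_1(G)$ and $v'=p_2(H)\,v$. These are again scalar vectors. Multiplying the block matrices gives
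\begin{align*}
u\,\mathsf a(p)&=(u\,\mathsf a(p_1))\,p_2+u'\mathsf a(p_2),\\
\mathsf b(p)\,v&=p_1\,(\mathsf b(p_2)\,v)+\mathsf b(p_1)\,v',\\
u\,\mathsf c(p)\,v&=u\,\mathsf c(p_1)\,v'+(u\,\mathsf a(p_1))(\mathsf b(p_2)\,v)+u'\mathsf c(p_2)\,v .
\end{align*}
The first two formulas have size at most $s_1^2+s_2^2+\max(s_1,s_2)\le s^2$. The third has size at most $s_1^3+s_2^3+s_1^2+s_2^2\le s^3$.

Every vector that occurs in the recursion is $u$ or $v$ multiplied by the values of disjoint subformulas at $G$ or $H$. It therefore has polynomial bit length and can be computed in polynomial time.
\end{proof}

\subsection{The coefficients of a factor}

For a polynomial $p$ with rational coefficients, let $\|p\|$ be the largest absolute value of a coefficient.

\begin{lemma}\label{lem:height}
If $f=gh$ has degree $d\ge1$, then $\|g\|\,\|h\|\le2\,(2d)^{2d^3}\|f\|$.
\end{lemma}

\begin{proof}
For homogeneous polynomials the norm is multiplicative, since a word splits in only one way into a prefix and a suffix of prescribed lengths. We reduce to this case by weighting the degrees.

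Put $K=2d$. For $\rho\ge1$, let $\gamma_i=\rho^i\|g^{(i)}\|$ and $\eta_j=\rho^j\|h^{(j)}\|$. Try the values $\rho=K^{2k}$ for $k=0,1,\ldots,d^2$. If $i>i'$ and $\gamma_i,\gamma_{i'}$ are nonzero, the ratio $\gamma_i/\gamma_{i'}$ grows by a factor of at least $K^2$ when $k$ increases by one. So it lies strictly between $1/K$ and $K$ for at most one $k$. The same holds for the $\eta_j$. There are at most $\binom{d+1}{2}\le d^2$ such pairs for $g$ and $h$ together.

Hence there is a $\rho\le K^{2d^2}$ for which the largest weight $\gamma_i$ of $g$ is at least $K$ times each of its other weights, and likewise for the largest weight $\eta_j$ of $h$. The part $f^{(i+j)}$ is the sum of $g^{(i)}h^{(j)}$ and at most $d$ other products $g^{(i')}h^{(j')}$. Therefore
\[
\rho^{d}\|f\|\ \ge\ \rho^{i+j}\|f^{(i+j)}\|\ \ge\ \gamma_i\eta_j\Bigl(1-\frac dK\Bigr)\ \ge\ \frac12\,\|g\|\,\|h\|. \qedhere
\]
\end{proof}

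\end{document}
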